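\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\sA}{\mathsf A}
\newcommand{\sS}{\mathsf S}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\op}{\mathrm{op}}
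\newcommand{\inj}{\mathrm{inj}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks[2]
\title{Parisi formula and injective norm\\ for invariant log-concave random tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider random tensors of order $p\ge3$ whose law is log-concave and invariant under independent rotations of the $p$ indices. When $p$ is even, invariance under one common rotation is enough. No independence of the entries and no bound on their cumulants is assumed. We prove that every $p$-spin glass with such couplings has, at every temperature and up to a polynomially small error, the free energy of the Gaussian model with the same covariance. In particular, the Parisi formula holds and the injective norm has the Gaussian limit. This establishes the universality of $p$-spin glasses with correlated disorder predicted by Bonzom, Gurau and Smerlak~\cite{BGS}, for all convex potentials and, under a cutoff, for all polynomial potentials with small coefficients. The corresponding statements for $p=2$ are false.
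\end{abstract}

\section{Introduction}

\subsection{Background and tensor model.}

Let $p\ge3$ be fixed, let $\F\in\{\R,\C\}$, and let $J$ be a random element of $\cT:=(\F^N)^{\otimes p}$. We regard $\cT$ as a real Euclidean space of dimension $n\in\{N^p,2N^p\}$, whose inner product is the real part of the Hermitian one. Let $\B$ be the unit ball of $\F^N$, and put $x(z):=z_1\otimes\cdots\otimes z_p$ for $z\in\B^p$. Given $\beta>0$ and a finite nonzero measure $\nu$ on $\B^p$, the free energy and the injective norm of $J$ are
\begin{equation}\label{eq:model}
 F_{\beta,\nu}(J):=\frac1N\log\int e^{\beta\sqrt N\ip{J}{x(z)}}\,\nu(\dd z),
 \qquad
 \|J\|_\inj:=\max_{z\in\B^p}\ip{J}{x(z)}.
\end{equation}
For real $J$ and $z_1=\cdots=z_p=S/\sqrt N$, the exponent is $\beta$ times the $p$-spin Hamiltonian
\begin{equation}\label{eq:pspin}
 H_N(S)=N^{-(p-1)/2}\sum_{i_1,\ldots,i_p}J_{i_1\cdots i_p}S_{i_1}\cdots S_{i_p}.
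\end{equation}

For independent standard Gaussian entries, the limiting free energy of \eqref{eq:pspin} is given by the Parisi formula on the hypercube~\cite{Ta1,Pa} and by the Crisanti--Sommers formula on the sphere~\cite{Ta2,Chen}. The maximum of $H_N/N$ on the sphere converges to an explicit constant $E_0(p)$~\cite{ABC}. The injective norm satisfies $N^{-1/2}\|J\|_\inj\to\sqrt p\,E_0(p)$; the upper bound is due to Dartois and McKenna~\cite{DM1} and the lower bound to Bates and Sohn~\cite[Corollary~2.11]{BS}. Universality of the free energy is known for independent non-Gaussian couplings, see~\cite{CH,AC,SS}. The extent of universality for the injective norm is raised as a problem in~\cite{DM2}, which gives upper bounds for several non-Gaussian models.

The basic examples with dependent entries are the invariant ensembles. For matrices they are not universal, since the norm and the free energy depend on the limiting spectral law (see~\cite{OAI} for Ising spins). For $p\ge3$, Gurau~\cite{Gu} showed that under a scaling hypothesis on the cumulants, the invariant polynomials of any fixed degree have Gaussian limits. Bonzom, Gurau and Smerlak~\cite{BGS} then considered spin glasses whose couplings $T\in(\C^N)^{\otimes p}$ have density proportional to
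\begin{equation}\label{eq:BGS}
 \exp\bigl(-N^{p-1}(|T|^2+V(T))\bigr),
\end{equation}
with $V$ invariant under $U(N)^p$. By a Feynman expansion and the replica method, they predicted that the only effect of $V$ on the free energy is to renormalize the variance of the couplings. This does not follow from Gurau's theorem, because the quantities in \eqref{eq:model} are not determined by polynomials of fixed degree. To our knowledge the prediction has remained unproved, even for the quartic potential that is the main example of~\cite{BGS}. General comparisons between log-concave and Gaussian vectors, such as~\cite{EL}, lose logarithmic factors and so do not identify the limit either.

\subsection{Main results.}

A random vector is log-concave if it has a log-concave density on some affine subspace. It is isotropic if it is centered with identity covariance. For $I\subset\{1,\ldots,p\}$ and $O\in O(N)$, let $O_I$ be the map on $\cT$ which applies $O$ to each index in $I$ and leaves the others unchanged.

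\begin{assumption}\label{ass}
The tensor $J$ has the following two properties.
\begin{enumerate}
\item[(i)] \textit{(Log-concavity)} It is centered and log-concave, with covariance $\Sigma\le\Id$.
\item[(ii)] \textit{(Symmetry)} Each $i\in\{1,\ldots,p\}$ belongs to a set $I$ of even cardinality such that $O_IJ$ has the law of $J$ for all $O\in O(N)$.
\end{enumerate}
\end{assumption}

Condition (ii) holds for every $p\ge3$ if the law is invariant under $O(N)^p$ or $U(N)^p$. For even $p$ it holds if the law is invariant under $J\mapsto O^{\otimes p}J$, so symmetric tensors of even order are included.

\begin{theorem}[Universality of the free energy]\label{thm:main}
Let $p\ge3$ and suppose that Assumption~\ref{ass} holds. Let $G$ be the centered Gaussian tensor with covariance $\Sigma$. Then, for all $\beta>0$ and all $\nu$,
\begin{equation}\label{eq:main}
 \bigl\|F_{\beta,\nu}(J)-\E F_{\beta,\nu}(G)\bigr\|_{L^2}\le C\beta N^{-1/240},
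\end{equation}
where $C$ depends only on $p$. Moreover, for every nonempty compact $\Omega\subset\B^p$,
\begin{equation}\label{eq:max}
 \Bigl\|\max_{z\in\Omega}\ip{J}{x(z)}-\E\max_{z\in\Omega}\ip{G}{x(z)}\Bigr\|_{L^2}
 \le CN^{1/2-1/240}.
\end{equation}
\end{theorem}

The exponent $1/240$ has not been optimized. Since $O(N)^p$ acts irreducibly on $(\R^N)^{\otimes p}$, an invariant law has mean zero and scalar covariance. The Gaussian limits recalled above therefore give the next statement. For symmetric tensors we also use Banach's theorem that the injective norm is $\max_{|u|=1}|\ip{J}{u^{\otimes p}}|$.

\begin{corollary}\label{cor:parisi}
Let $J=J_N$ be real log-concave tensors of one of the following two kinds.
\begin{enumerate}
\item[(a)] $p\ge3$, the law of $J$ is $O(N)^p$-invariant, and $\E|J|^2=N^p$.
\item[(b)] $p\ge4$ is even, and $J$ is $O(N)$-invariant and isotropic in the space of symmetric tensors.
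\end{enumerate}
At every temperature, the free energy of \eqref{eq:pspin} converges in $L^2$ to the Parisi value for Ising spins and to the Crisanti--Sommers value for spherical spins. Furthermore, $N^{-1/2}\|J\|_\inj$ converges in $L^2$ to $\sqrt p\,E_0(p)$ in case (a) and to $E_0(p)$ in case (b).
\end{corollary}

Case (a) contains, after rescaling, the uniform measure on any $O(N)^p$-invariant convex body of tensors.

We next turn to the model \eqref{eq:BGS}. A \emph{bubble} $\Gamma$ is a connected bipartite multigraph in which every vertex meets exactly one edge of each color $1,\ldots,p$. Its number of vertices is $|\Gamma|$. The invariant $\tr_\Gamma(T)$ is obtained by placing $T$ on one vertex class and $\overline T$ on the other, and contracting the $i$th indices along the edges of color $i$. A \emph{flattening} of a tensor is a matrix obtained by dividing its indices into row and column indices. For a probability measure $\varrho$ on $\{S\in\R^N:|S|^2\le N\}$, set
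\[
 f_N(T):=\frac1N\log\int e^{2\beta\ip{T}{S^{\otimes p}}}\varrho(\dd S),
 \qquad v_N:=\frac1N\E|T|^2.
\]
Let $T_0$ be the Gaussian tensor given by \eqref{eq:BGS} with $V=0$.

\begin{corollary}\label{cor:BGS}
Let $p\ge3$, and let $T$ have the density \eqref{eq:BGS} in one of the following situations.
\begin{enumerate}
\item[(a)] $V$ is any convex $U(N)^p$-invariant function, possibly depending on $N$.
\item[(b)] $V=\operatorname{Re}\sum_\Gamma t_\Gamma\tr_\Gamma$ is a finite sum with $\sum_\Gamma|t_\Gamma||\Gamma|^22^{|\Gamma|}\le1$, and the density is restricted to the set $\mathcal D$ on which every flattening with at least one row index and one column index has operator norm at most $2$.
\end{enumerate}
Then
\[
 \bigl\|f_N(T)-\E f_N(\sqrt{v_N}\,T_0)\bigr\|_{L^2}\le C\beta N^{-1/240}.
\]
Case (a) includes $V=t\Tr(T_{(1)}T_{(1)}^*)^2$ for every $t>0$, where $T_{(1)}$ is the $N\times N^{p-1}$ flattening along the first index. For this potential, $v_N\to(\sqrt{1+8t}-1)/(4t)$.
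\end{corollary}

The last limit is the value predicted in~\cite[(20)]{BGS}. In case (b) the density need not be integrable without a cutoff. The same device is used for matrix models in~\cite{GM}, and $\Prob(T_0\in\mathcal D)\to1$.

\begin{remark}
Three examples explain the role of the hypotheses.

First, the theorem fails for $p=2$. A uniform point of the operator norm ball has asymptotically arcsine singular values. When its entries are scaled to unit variance, its norm is $(\sqrt2+o(1))\sqrt N$, whereas the Gaussian value is $(2+o(1))\sqrt N$.

Second, concentration cannot replace log-concavity. Let $G$ be standard Gaussian and let $u_1,\ldots,u_p$ be independent uniform unit vectors. The tensor $G+\lambda\sqrt N\,u_1\otimes\cdots\otimes u_p$ is invariant, has covariance $(1+o(1))\Id$, and satisfies a logarithmic Sobolev inequality uniformly in $N$. Its injective norm is at least $(\lambda-o(1))\sqrt N$.

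Third, $J$ need not be close to $G$. Apply the first example to $N^2\times N^2$ matrices and view the result as a tensor of order four. It satisfies Assumption~\ref{ass}. Comparing singular values shows that in every coupling $|J-G|\ge cN^2$, and hence $\|J-G\|_\inj\ge c\sqrt N$, with high probability.
\end{remark}

\begin{remark}
We do not treat nonconvex potentials with large coefficients, or symmetric tensors of odd order. In the latter case our main lemma is false, as explained after Lemma~\ref{lem:level}.
\end{remark}

\subsection{Proof strategy.}

We interpolate between $J$ and $G$ at constant covariance. By the Poincar\'e inequality, the derivative of $NF_{\beta,\nu}$ along the interpolation is at most about $N^{p/2}$ times the Hilbert--Schmidt norm of its third derivative in the disorder. The trivial bound on this norm is $N^{3/2}$, which is far too large. After averaging over a small Gaussian noise, the bound becomes $N^{3/2}(\E|R|^3)^{1/2}$. Here $R=\ip{x(z)}{x(z')}$, and $z,z'$ are Gibbs samples for two independently perturbed copies of the disorder. If $R$ is of size $N^{-p/2}$, as it is for independent uniform vectors, the total is $N^{3/2-p/4}$. This is $o(N)$ exactly when $p>2$.

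The task is thus to prove disorder chaos at nearly the optimal scale for an unknown log-concave law. We show that it follows from symmetry, for any equivariant rule of choosing a vector from the disorder. Stochastic localization writes the perturbed disorder as an equivariant function of a Brownian motion, with a controlled derivative, as in the work of Mikulincer and Shenfeld~\cite{MS}. As in Chatterjee's spectral approach to chaos~\cite{Cha}, it is then enough to bound the low degree Hermite components of the rule.

This last bound, Lemma~\ref{lem:level}, is the main new ingredient. It must hold for arbitrarily many Gaussian tensors and lose only a power of the degree, since the degrees we meet are a small power of $N$. It can be viewed as a finite $N$ counterpart of the ultracontractivity of the free Ornstein--Uhlenbeck semigroup~\cite{Bi,Boz}. Its proof expands equivariant polynomials in graphs with distinct indices, as in~\cite{KMW}, and separates the indices into blocks, as in color coding~\cite{AYZ}. The open paths of these graphs are then grown one edge at a time, using a fourth moment computation familiar from random tensor networks~\cite{HNQ}. The result is an inequality that bounds a moment of the overlap by a small multiple of its own square root.

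\subsection{Notations and conventions.}

We write $|\cdot|$ for the Euclidean norm of a vector or tensor of any order, and $[N]=\{1,\ldots,N\}$. We assume $N\ge2$. Constants $C$ depend only on $p$ and on the fixed integers $q,k$ when these are present. The letters $\zeta,\zeta'$ denote standard Gaussian vectors in $\cT$, independent of each other and of the disorder, and $P_uf(y):=\E f(y+\sqrt u\,\zeta)$.

For a square integrable function $g$ of Gaussian variables, $g^{=d}$ is its component in the Wiener chaos of degree $d$, and $Dg$ is its Malliavin derivative. We use the identity $\E|Dg|^2=\sum_dd\,\E|g^{=d}|^2$, see~\cite[Section~1.2]{Nu}.

\subsection{Organization.}

Section~\ref{sec:prelim} collects the facts on log-concave measures that we need. Section~\ref{sec:main} derives Theorem~\ref{thm:main} from Lemma~\ref{lem:level}, and Section~\ref{sec:level} proves that lemma. Corollary~\ref{cor:BGS} is proved in Appendix~\ref{app}.

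\section{Preliminaries}\label{sec:prelim}

\subsection{Settings.}\label{sec:settings}

We may assume that $J$ is compactly supported and that $\Sigma$ is invertible. Indeed, condition $J+\varepsilon\zeta$ on the ball of radius $1/\varepsilon$, recenter it, and shrink it if necessary so that its covariance is at most $\Id$. The result satisfies Assumption~\ref{ass}. As $\varepsilon\to0$ with $N$ fixed, it converges to $J$ in law and in second moments. Since $F_{\beta,\nu}$ is Lipschitz, \eqref{eq:main} passes to the limit.

Let $\mathcal G$ be the compact group of all $U\in O(N)^p$ that preserve the law of $J$. It acts on $\cT$ and $\B^p$, with $x(Uz)=Ux(z)$, and it commutes with $\Sigma$. Hence
\[
 J=\Sigma^{1/2}\xi,\qquad G\overset{d}{=}\Sigma^{1/2}\zeta,
\]
where $\xi$ is isotropic, log-concave, compactly supported and $\mathcal G$-invariant.

Let $\nu_U$ be the image of $\nu$ under $U$, let $\dd U$ be the Haar probability measure on $\mathcal G$, and define
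\begin{equation}\label{eq:Phi}
 \Phi(y):=\int_{\mathcal G}\log\Bigl(\int e^{\beta\sqrt N\ip{\Sigma^{1/2}y}{x(z)}}\nu_U(\dd z)\Bigr)\dd U.
\end{equation}
The derivatives of $\Phi$ of every positive order are bounded. By invariance,
\begin{equation}\label{eq:PhiF}
 \E\Phi(\xi)=N\E F_{\beta,\nu}(J),\qquad \E\Phi(\zeta)=N\E F_{\beta,\nu}(G).
\end{equation}
Let $\mu_{y,U}$ be the Gibbs probability measure on $\B^p$ associated with the inner integral in \eqref{eq:Phi}, and put $\mu_y:=\int\mu_{y,U}\,\dd U$. For $U'\in\mathcal G$, the image of $\mu_{y,U}$ under $U'$ is $\mu_{U'y,U'U}$. Therefore
\begin{equation}\label{eq:equiv}
 \mu_{U'y}\ \text{is the image of}\ \mu_y\ \text{under}\ U'.
\end{equation}

\subsection{Poincar\'e inequality and stochastic localization.}

For $t\ge0$ and $\theta\in\cT$, reweight the law of $\xi$ by $e^{\ip\theta y-t|y|^2/2}$ and normalize. Let $a(t,\theta)$ and $A(t,\theta)$ be the mean and covariance of the resulting measure, so that $\nabla_\theta a=A$. For a standard Brownian motion $W$ in $\cT$, the stochastic localization process of Eldan~\cite{El}, in the form used in~\cite{KL}, is
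\begin{equation}\label{eq:SDE}
 \dd\theta_t=a(t,\theta_t)\,\dd t+\dd W_t,\qquad\theta_0=0,\qquad A_t:=A(t,\theta_t).
\end{equation}
The drift is smooth and globally Lipschitz in $\theta$, because $\xi$ is compactly supported.

\begin{theorem}\label{thm:known}
There is a universal constant $C_0\ge1$ such that the following hold for every compactly supported isotropic log-concave vector $\xi$ in dimension $n\ge2$.
\begin{enumerate}
\item[(i)] For smooth $f$, $\operatorname{Var}f(\xi)\le C_0\log n\;\E|\nabla f(\xi)|^2$.
\item[(ii)] For $t>0$, the vector $\theta_t$ has the law of $t\xi+\sqrt t\,\zeta$, and $\|A_t\|_\op\le1/t$.
\item[(iii)] The time $\tau:=\inf\{t:\|A_t\|_\op\ge2\}$ satisfies
\[
 \Prob(\tau\le t)\le e^{-1/(C_0t)}\qquad\text{for }0<t\le\tau_0:=(C_0\log^2n)^{-1}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) is the main result of~\cite{Kl}. For the law in (ii), see~\cite{KP,KL}; the bound on $A_t$ is the Brascamp--Lieb inequality. Part (iii) is~\cite[Theorem~61]{KL}, in the numbering of the arXiv version.
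\end{proof}

The logarithm in (i) has recently been removed, see~\cite{BKL}, but we do not need this.

\subsection{Basic estimates.}

\begin{lemma}[Derivative of the localization process]\label{lem:SDE}
Let $0<s\le1$ and $0<t_*\le2/s$. As a function of $W$, the vector $\theta_{t_*}$ satisfies $\theta_{t_*}(UW)=U\theta_{t_*}(W)$ for $U\in\mathcal G$. Moreover, there is a random variable $\Lambda$ such that, for every fixed $q$,
\[
 \sup_{v\le t_*}\|D_v\theta_{t_*}\|_\op\le\frac\Lambda s,
 \qquad
 \E\bigl[\Lambda^2\mathbf 1\{\Lambda>15/\tau_0\}\bigr]\le CN^{-q}.
\]
\end{lemma}

\begin{proof}
The first claim follows from $a(t,U\theta)=Ua(t,\theta)$ and pathwise uniqueness in \eqref{eq:SDE}. The solution is Malliavin differentiable~\cite[Section~2.2]{Nu}, with $D_v\theta_v=\Id$ and $\partial_tD_v\theta_t=A_tD_v\theta_t$ for $t\ge v$. Put $\tau':=\min(\tau,\tau_0)\le1$. We bound $\|A_t\|_\op$ by $2$ before time $\tau'$ and by $1/t$ afterwards. Gr\"onwall's inequality gives
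\[
 \|D_v\theta_{t_*}\|_\op\le\exp\Bigl(\int_0^{2/s}\|A_t\|_\op\,\dd t\Bigr)\le\frac{2e^2}{s\tau'}\le\frac{15}{s\tau'}.
\]
Take $\Lambda:=15/\tau'$. By Theorem~\ref{thm:known}(iii) and a dyadic decomposition,
\[
 \E\bigl[\tau^{-2}\mathbf 1\{\tau<\tau_0\}\bigr]\le\sum_{j\ge0}4^{j+1}\tau_0^{-2}e^{-2^j\log^2n}\le CN^{-q}.\qedhere
\]
\end{proof}

The second estimate is an approximate Gaussian integration by parts. It is closely related to the bound on Stein kernels under a spectral gap in~\cite{CFP}.

\begin{lemma}\label{lem:IBP}
For smooth $\Psi:\cT\to\R$,
\[
 \bigl|\E\bigl[\ip{\xi}{\nabla\Psi(\xi)}-\Delta\Psi(\xi)\bigr]\bigr|
 \le C_0\sqrt n\,\log n\,\bigl(\E|\nabla^3\Psi(\xi)|^2\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $M:=\E\nabla^2\Psi(\xi)$ and $b(y):=\nabla\Psi(y)-My$. Isotropy gives $\E\ip\xi{M\xi}=\Tr M=\E\Delta\Psi(\xi)$, so the expectation on the left is $\E\ip{\xi}{b(\xi)-\E b(\xi)}$. Applying Theorem~\ref{thm:known}(i) twice, coordinate by coordinate, we get
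\[
 \E|b(\xi)-\E b(\xi)|^2\le C_0\log n\;\E|\nabla^2\Psi(\xi)-M|^2\le(C_0\log n)^2\,\E|\nabla^3\Psi(\xi)|^2.
\]
The claim follows from the Cauchy--Schwarz inequality and $\E|\xi|^2=n$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We first prove the chaos estimate and then use it to control the interpolation. This gives the theorem when $\beta$ is at most a small power of $N$. Larger $\beta$ are handled by discretization.

\subsection{Disorder chaos for equivariant rules}

Fix a nonempty set $I$ of even cardinality such that $O_I\in\mathcal G$ for all $O\in O(N)$. A Markov kernel $\pi$ from $\cT$ to the unit ball of $\R^N$ is \emph{equivariant} if $\pi(O_Iy,\cdot)$ is the image of $\pi(y,\cdot)$ under $O$, for all $O$ and $y$.

\begin{proposition}[Disorder chaos]\label{prop:chaos}
Let $\pi$ be equivariant, let $s,t\in(0,1]$, and let $u\ge s$. Given $\xi,\zeta,\zeta'$, draw $\sigma$ and $\sigma'$ independently from $\pi(\sqrt t\,\xi+\sqrt u\,\zeta,\cdot)$ and $\pi(\sqrt t\,\xi+\sqrt u\,\zeta',\cdot)$. Then, for every fixed integer $q\ge2$,
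\[
 \|\ip\sigma{\sigma'}\|_{L^{2q}}\le Cs^{-6}(\log N)^{15}N^{-1/2}.
\]
\end{proposition}

The proof rests on a statement about Gaussian tensors. Let $X=(X^1,X^2,\ldots)$ be a finite or infinite sequence of independent standard Gaussian tensors in $(\R^N)^{\otimes k}$. Let $O\cdot X$ be the sequence obtained by applying $O^{\otimes k}$ to every term. We call a function $g(X)\in(\R^N)^{\otimes2q}$ \emph{admissible} if it takes values in the convex hull of $\{\sigma^{\otimes2q}:|\sigma|\le1\}$, and if for each $O\in O(N)$
\[
 g(O\cdot X)=O^{\otimes2q}g(X)\qquad\text{almost surely}.
\]

\begin{lemma}[Level inequality]\label{lem:level}
Let $k\ge2$ be even and let $g$ be admissible. For all $d\ge0$,
\begin{equation}\label{eq:level}
 \E|g^{=d}|^2\le C(d+1)^{5q/2}N^{-q/2}\,\E|g|,
\end{equation}
where $C$ depends only on $k$ and $q$.
\end{lemma}

The parity of $k$ is essential. For $k=3$, the vector $h_a=\sum_bX^1_{abb}$ is equivariant, and $g=(h/|h|)^{\otimes2q}$ has most of its norm in degree $2q$. We prove Lemma~\ref{lem:level} in Section~\ref{sec:level}.

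\begin{proof}[Proof of Proposition~\ref{prop:chaos}]
Set $f(y):=\int\sigma^{\otimes2q}\pi(y,\dd\sigma)$, so that $|f|\le1$. Let $r:=u/2$ and $Y:=\sqrt t\,\xi+\sqrt r\,\zeta$. By Jensen's inequality,
\[
 \E\ip\sigma{\sigma'}^{2q}=\E|P_uf(\sqrt t\,\xi)|^2\le\E|P_rf(Y)|^2=:\psi.
\]
If $\psi\le N^{-q}$ we are done, so assume $\psi>N^{-q}$.

We first bound the gradient of $P_rf$. Given $\xi$, expand $\zeta\mapsto f(\sqrt t\,\xi+\sqrt u\,\zeta)$ in Hermite polynomials. Let $c_j$ be the squared norm of the part of degree $j$, averaged over $\xi$. Then $\sum_jc_j\le1$. The function $\zeta\mapsto P_rf(Y)$ is the image of this function under the Ornstein--Uhlenbeck operator with correlation $2^{-1/2}$. Hence $\psi=\sum_j2^{-j}c_j$ and, with $j_0:=\lceil q\log_2N\rceil$,
\begin{equation}\label{eq:energy}
 r\,\E|\nabla P_rf(Y)|^2=\sum_jj2^{-j}c_j\le j_0\psi+j_02^{-j_0}\le2j_0\psi.
\end{equation}
Also $\sqrt r\,\nabla P_rf(y)=\E[f(y+\sqrt r\,\zeta)\otimes\zeta]$, so Bessel's inequality gives $r|\nabla P_rf|^2\le1$ everywhere.

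We now pass to Wiener space. Put $t_*:=t/r\le2/s$ and $\widetilde Y:=\sqrt{r/t_*}\,\theta_{t_*}$. By Theorem~\ref{thm:known}(ii), $\widetilde Y$ has the law of $Y$. Define $g:=P_rf(\widetilde Y)$, so that $\E|g|^2=\psi$. Write $\cT=(\R^N)^{\otimes k}\otimes\mathcal K$, where $k=|I|$ and the Euclidean space $\mathcal K$ carries the remaining indices and, if $\F=\C$, the real and imaginary parts. An orthonormal basis of $\mathcal K\otimes L^2[0,t_*]$ identifies $W$ with a sequence $X$ as above, and $O_IW$ with $O\cdot X$. By Lemma~\ref{lem:SDE} and the equivariance of $\pi$, the function $g$ is admissible.

The chain rule gives $|Dg|^2\le s^{-2}\Lambda^2\,r|\nabla P_rf(\widetilde Y)|^2$. We use \eqref{eq:energy} on the event $\Lambda\le15/\tau_0$ and the pointwise bound on its complement. This yields
\[
 \sum_dd\,\E|g^{=d}|^2\le Cs^{-2}\bigl((\log N)^4j_0\psi+N^{-q}\bigr)\le Q\psi,
 \qquad Q:=Cs^{-2}(\log N)^5\ge1.
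\]
Thus the degrees $d>2Q$ carry at most half of $\psi$. Since $\E|g|\le\psi^{1/2}$, Lemma~\ref{lem:level} gives
\[
 \frac\psi2\le\sum_{d\le2Q}\E|g^{=d}|^2\le CQ^{5q/2+1}N^{-q/2}\psi^{1/2}.
\]
Therefore $\psi\le CQ^{5q+2}N^{-q}\le CQ^{6q}N^{-q}$. Taking the root of order $2q$ proves the proposition.
\end{proof}

\subsection{Comparison between \texorpdfstring{$J$ and $G$}{J and G}}

\begin{proposition}[Free energy comparison]\label{prop:compare}
For all $\beta>0$, all $\nu$ and all $s\in(0,1]$,
\[
 |\E F_{\beta,\nu}(J)-\E F_{\beta,\nu}(G)|\le C\beta\sqrt s+C\beta^3s^{-9p}(\log N)^{C}N^{-(p-2)/4}.
\]
\end{proposition}

\begin{proof}
For $0\le t\le1$, define
\[
 \phi(t):=\E\Phi\bigl(\sqrt t\,\xi+\sqrt{1+s-t}\,\zeta\bigr).
\]
We have $|\Phi(y+y')-\Phi(y)|\le\beta\sqrt N\|\Sigma^{1/2}y'\|_\inj$. A $1/(2p)$-net in each factor of $\B^p$ gives a set of $e^{CN}$ points on which the maximum is at least half the injective norm. Since $\Sigma\le\Id$, it follows that $\E\|G\|_\inj\le C\sqrt N$. As $\phi(1)=\E\Phi(\xi+\sqrt s\,\zeta)$ and $\phi(0)=\E\Phi(\zeta'+\sqrt s\,\zeta)$, we obtain
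\begin{equation}\label{eq:ends}
 |\phi(1)-\E\Phi(\xi)|+|\phi(0)-\E\Phi(\zeta)|\le C\beta\sqrt s\,N.
\end{equation}

Fix $t\in(0,1)$, and put $u:=1+s-t\ge s$ and $\Psi(y):=P_u\Phi(\sqrt t\,y)$. The heat equation gives $\phi'(t)=(2t)^{-1}\E[\ip\xi{\nabla\Psi(\xi)}-\Delta\Psi(\xi)]$. Since $\nabla^3\Psi(y)=t^{3/2}P_u\nabla^3\Phi(\sqrt t\,y)$, Lemma~\ref{lem:IBP} yields
\begin{equation}\label{eq:derivative}
 |\phi'(t)|\le CN^{p/2}\log N\,\bigl(\E|P_u\nabla^3\Phi(\sqrt t\,\xi)|^2\bigr)^{1/2}.
\end{equation}

Let $x^1,x^2,x^3$ be the images under $x(\cdot)$ of independent samples from $\mu_{y,U}$. Let $m_{abc}(y)$ be the mean of $x^a\otimes x^b\otimes x^c$, averaged also over $U$, with tensor products taken over $\R$. The third derivative of a log-partition function is a third cumulant, so
\[
 \nabla^3\Phi=\beta^3N^{3/2}(\Sigma^{1/2})^{\otimes3}\bigl(m_{111}-m_{112}-m_{121}-m_{211}+2m_{123}\bigr).
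\]
Take $y=\sqrt t\,\xi+\sqrt u\,\zeta$, and let primes denote a second copy of $(\zeta,U,x^1,x^2,x^3)$, conditionally independent given $\xi$. Then
\[
 \E|P_um_{abc}(\sqrt t\,\xi)|^2=\E\bigl[\ip{x^a}{x'^a}\ip{x^b}{x'^b}\ip{x^c}{x'^c}\bigr].
\]
Each of the three factors has the law of $R:=\ip{x(z)}{x(z')}$, where $z$ and $z'$ are drawn independently from $\mu_{\sqrt t\xi+\sqrt u\zeta}$ and $\mu_{\sqrt t\xi+\sqrt u\zeta'}$. By H\"older's inequality and $\Sigma\le\Id$,
\begin{equation}\label{eq:third}
 \bigl(\E|P_u\nabla^3\Phi(\sqrt t\,\xi)|^2\bigr)^{1/2}\le6\beta^3N^{3/2}(\E|R|^3)^{1/2}.
\end{equation}

We have $|R|\le\prod_{i=1}^p|z_i^*z_i'|$. For each $i$, choose $I\ni i$ as in Assumption~\ref{ass}(ii). If $\F=\R$, the law of $z_i$ under $\mu_y$ is an equivariant kernel by \eqref{eq:equiv}. If $\F=\C$, the same is true of the law of the vector $\sigma$ chosen between $\operatorname{Re}z_i$ and $\operatorname{Im}z_i$ by a fair coin. In that case $|z_i^*z_i'|$ is at most the sum of the absolute values of four real inner products, each with moment of order $2q$ at most $4\E\ip\sigma{\sigma'}^{2q}$. In both cases, Proposition~\ref{prop:chaos} with $q=2p$ and H\"older's inequality give
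\[
 \E|R|^3\le\prod_{i=1}^p\|z_i^*z_i'\|_{L^{3p}}^3\le Cs^{-18p}(\log N)^{45p}N^{-3p/2}.
\]
Inserting this in \eqref{eq:third} and \eqref{eq:derivative}, we find
\[
 |\phi'(t)|\le C\beta^3s^{-9p}(\log N)^CN^{3/2-p/4}.
\]
Now integrate over $t$ and use \eqref{eq:ends} and \eqref{eq:PhiF}.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $s=N^{-1/120}$. Then $s^{-9p}N^{-(p-2)/4}=N^{(20-7p)/40}\le N^{-1/40}$, because $p\ge3$. With $\beta_0:=N^{1/150}$, Proposition~\ref{prop:compare} gives, for all $\nu$,
\begin{equation}\label{eq:mean}
 |\E F_{\beta,\nu}(J)-\E F_{\beta,\nu}(G)|\le C\beta N^{-1/240}
\end{equation}
whenever $\beta\le\beta_0$.

Let $\beta>\beta_0$. Partition $\B^p$ into $M\le e^{CN\log N}$ Borel cells on each of which $x(\cdot)$ has diameter at most $N^{-p}$. Discard the cells of measure zero. Pick a point $z^j$ in the $j$th cell, let $\nu_j$ be the measure of that cell, and put $\nu':=\sum_j\nu_j^{\beta_0/\beta}\delta_{z^j}$. For every $y\in\cT$, both $\beta^{-1}F_{\beta,\nu}(y)$ and $\beta_0^{-1}F_{\beta_0,\nu'}(y)$ differ from
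\[
 \max_j\Bigl(\frac{\ip y{x(z^j)}}{\sqrt N}+\frac{\log\nu_j}{\beta N}\Bigr)
\]
by at most $N^{-p}|y|+(\beta_0N)^{-1}\log M$. For $y=J$ or $y=G$, this error has mean at most $CN^{-1/150}\log N$. Hence \eqref{eq:mean} for $(\beta_0,\nu')$ implies \eqref{eq:mean} for $(\beta,\nu)$.

The map $y\mapsto F_{\beta,\nu}(\Sigma^{1/2}y)$ is $\beta N^{-1/2}$-Lipschitz. Theorem~\ref{thm:known}(i) therefore gives $\operatorname{Var}F_{\beta,\nu}(J)\le C\beta^2N^{-1}\log N$, and \eqref{eq:main} follows. To obtain \eqref{eq:max}, choose a probability measure $\nu$ with support $\Omega$, divide \eqref{eq:main} by $\beta$, and let $\beta\to\infty$ using dominated convergence.
\end{proof}

\section{Proof of Lemma~\ref{lem:level}}\label{sec:level}

\subsection{Properties of the flattening norms}

All tensors in this section are real, and we call the positions of their indices \emph{slots}. For a tensor $f$ and a set $\sA$ of its slots, let $f_\sA$ be the flattening whose rows are indexed by the slots in $\sA$. Define
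\[
 \|f\|_\sA:=\bigl(\Tr(f_\sA f_\sA^T)^2\bigr)^{1/4},\qquad
 \cN_w(f):=\Bigl(\sum_\sA w(\sA)\|f\|_\sA^4\Bigr)^{1/4},
\]
where $w$ is a family of nonnegative weights. Thus $\|f\|_\sA$ is a Schatten norm of order four. It is at most $|f|$, is unchanged when $\sA$ is replaced by its complement, and is multiplicative under tensor products. The function $\cN_w$ is a seminorm.

\begin{lemma}\label{lem:flat}
\begin{enumerate}
\item[(i)] Partition the range of one slot, and let $f=\sum_jf^{(j)}$ be the corresponding decomposition of $f$. Then $\cN_w(f^{(j)})\le\cN_w(f)$ and $\cN_w(f)^2\le\sum_j\cN_w(f^{(j)})^2$.
\item[(ii)] Let $f\in\mathcal H_0\otimes\mathcal H_1\otimes\mathcal H_2$ be deterministic, with slots numbered $0,1,2$. Let $Z:\mathcal H_0\to\R^m$ have independent standard Gaussian entries and act on slot $0$. Then
\[
 \E\|Zf\|_{\{0,1\}}^4\le m^2\|f\|_{\{0,1\}}^4+2m\|f\|_{\{1\}}^4.
\]
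\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix $\sA$. Passing to the complement if necessary, assume that the partitioned slot is a column slot. Then $f_\sA f_\sA^T=\sum_jf^{(j)}_\sA(f^{(j)}_\sA)^T$ is a sum of positive semidefinite matrices. Hence $\|f^{(j)}\|_\sA\le\|f\|_\sA$ and $\|f\|_\sA^2\le\sum_j\|f^{(j)}\|_\sA^2$. The triangle inequality in $\ell^2(w)$ completes the proof.

(ii) View $f$ as a family of matrices $f_x$, where $x$ runs over an orthonormal basis of $\mathcal H_0$, with rows in $\mathcal H_1$ and columns in $\mathcal H_2$. Put
\[
 \alpha_1:=\|f\|_{\{0,1\}}^4=\Bigl|\sum_xf_x^Tf_x\Bigr|^2,\qquad
 \alpha_2:=\|f\|_{\{1\}}^4=\Bigl|\sum_xf_xf_x^T\Bigr|^2=\sum_{x,y}|f_x^Tf_y|^2.
\]
The matrices $M_a:=\sum_xZ_{ax}f_x$, $a\le m$, are independent and identically distributed, so
\[
 \E\|Zf\|_{\{0,1\}}^4=\E\Bigl|\sum_aM_a^TM_a\Bigr|^2=m(m-1)\alpha_1+m\,\E\Tr(M_1^TM_1)^2.
\]
By Wick's formula, the last expectation equals $\alpha_1+\alpha_2+\sum_{x,y}\Tr(f_x^Tf_y)^2\le\alpha_1+2\alpha_2$.
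\end{proof}

\subsection{Reduction to Gaussian matrices}

Both sides of \eqref{eq:level} are continuous in $g\in L^2$. Conditioning on $X^1,\ldots,X^K$ preserves admissibility, and so does the Ornstein--Uhlenbeck semigroup. We may therefore assume that $g$ is a bounded continuous function of finitely many tensors $X^1,\ldots,X^K$.

Suppose that \eqref{eq:level} is known for $k=2$, with a constant independent of the number of matrices. For general even $k$, take independent standard Gaussian $N\times N$ matrices $X^{c,j,i}$ and set
\[
 X_M^c:=\frac1{\sqrt M}\sum_{j=1}^MX^{c,j,1}\otimes\cdots\otimes X^{c,j,k/2},\qquad
 g_M:=g(X_M^1,\ldots,X_M^K).
\]
Then $g_M$ is an admissible function of these matrices. Let $M\to\infty$ with $N$ and $K$ fixed. By the central limit theorem, $(X_M^c)_c$ converges in law to $(X^c)_c$, so $\E|g_M|\to\E|g|$. In the same way, two copies of the matrices with correlation $\rho$ produce in the limit two Gaussian sequences with correlation $\rho^{k/2}$. Taking the expected inner product of the two values of $g$, we get
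\[
 \sum_d\rho^d\,\E|g_M^{=d}|^2\longrightarrow\sum_d\rho^{kd/2}\,\E|g^{=d}|^2,\qquad0<\rho<1.
\]
The coefficients of these series lie in $[0,1]$, so they converge as well: $\E|g_M^{=kd/2}|^2\to\E|g^{=d}|^2$. Thus \eqref{eq:level} for $g_M$ in degree $kd/2$ implies \eqref{eq:level} for $g$ in degree $d$.

From now on $k=2$. The variables are the entries $X^c_{ab}$, with $a,b\in[N]$ and $c\in[K]$, and $O$ acts by $X^c\mapsto OX^cO^T$.

\subsection{Decomposition into paths and cycles}

Put $\ell:=q+d$. If $N<12\ell^3$, then \eqref{eq:level} follows from $\E|g^{=d}|^2\le\E|g|^2\le\E|g|$. Assume therefore that $N\ge12\ell^3$, and set
\begin{equation}\label{eq:blocks}
 B:=2\ell^2,\qquad m:=\lfloor N/B\rfloor,\qquad\lambda:=\frac m\ell\ge\frac N{4\ell^3}\ge1.
\end{equation}
Fix $B$ disjoint subsets of $[N]$ of size $m$, and call them \emph{blocks}.

Expand each entry of $g^{=d}$ in Wick monomials of degree $d$, that is, in products of Hermite polynomials of the variables $X^c_{ab}$. A \emph{term} is a pair consisting of a position $(a_1,\ldots,a_{2q})\in[N]^{2q}$ and such a monomial. Distinct terms are orthogonal. To a term we attach a multigraph with vertices in $[N]$. It has an edge $ab$ for each factor $X^c_{ab}$ of the monomial, and a half-edge, called a \emph{leg}, at each $a_j$.

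Call a term \emph{separated} if every vertex that occurs has degree exactly two, counting legs, and these vertices lie in distinct blocks. A separated term has $\ell$ vertices. Its graph is a disjoint union of cycles and of $q$ paths that join the legs in pairs. Paths of length zero and cycles of length one or two are allowed. Let $h$ be the part of $g^{=d}$ formed by the separated terms.

\begin{lemma}\label{lem:separated}
We have $\E|h|^2\ge\frac12\E|g^{=d}|^2$.
\end{lemma}

\begin{proof}
Let $\Theta\in(\R^N)^{\otimes2q}\otimes(\R^N\otimes\R^N\otimes\R^K)^{\otimes d}$ be the kernel of $g^{=d}$, symmetric in the last $d$ factors, so that $\E|g^{=d}|^2=d!\,|\Theta|^2$. Since $g$ is equivariant, $\Theta$ is invariant under the action of $O(N)$ on its $2\ell$ slots with range $[N]$. The first fundamental theorem for the orthogonal group~\cite{We} gives
\[
 \Theta=\sum_\alpha\delta_\alpha\otimes c_\alpha,\qquad c_\alpha\in(\R^K)^{\otimes d}.
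\]
Here $\alpha$ runs over the perfect matchings of the $2\ell$ slots, and $\delta_\alpha$ is the product of the corresponding Kronecker symbols.

The Gram matrix $\ip{\delta_\alpha}{\delta_{\alpha'}}$ has nonnegative entries. Wick's formula gives $\sum_{\alpha'}\delta_{\alpha'}=\E\eta^{\otimes2\ell}$ for a standard Gaussian $\eta\in\R^N$. So every row sum of this matrix equals $\E|\eta|^{2\ell}=\prod_{j=0}^{\ell-1}(N+2j)$, and
\[
 |\Theta|^2\le\prod_{j=0}^{\ell-1}(N+2j)\sum_\alpha|c_\alpha|^2.
\]
The kernel of $h$ is the restriction of $\Theta$ to the multi-indices in $[N]^{2\ell}$ that take $\ell$ values in distinct blocks, each value twice. Such a multi-index determines one matching $\alpha$, and $\Theta$ equals $c_\alpha$ there. Each $\alpha$ arises from $\prod_{j=0}^{\ell-1}m(B-j)$ multi-indices. Thus $\E|h|^2$ is at least $\E|g^{=d}|^2$ times
\[
 \prod_{j=0}^{\ell-1}\frac{m(B-j)}{N+2j}\ge1-\frac{\ell B}N-\frac{\ell^2}{2B}-\frac{\ell^2}N\ge1-\frac16-\frac14-\frac1{12}=\frac12,
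\]
where we used $mB\ge N-B$.
\end{proof}

The \emph{type} $\omega$ of a separated term consists of the pairing of its legs and the lengths of its $q$ paths. There are at most $(2q)^q(d+1)^q$ types, and $h=\sum_\omega h_\omega$ is an orthogonal decomposition. For each type, we call one leg of each path its \emph{head} and the other its \emph{tail}.

\begin{lemma}\label{lem:paths}
Let $\omega$ be a type and let $\sA_\omega$ be its set of heads. Then
\[
 \E\|h_\omega\|_{\sA_\omega}^2\le4\lambda^{-q/2}\,\E|h_\omega|^2.
\]
\end{lemma}

\subsection{Proofs of Lemmas~\ref{lem:level} and~\ref{lem:paths}}

We first deduce the level inequality and then return to Lemma~\ref{lem:paths}.

\begin{proof}[Proof of Lemma~\ref{lem:level}]
Every flattening of $g$ has trace norm at most one, because $g$ is a convex combination of tensors $\sigma^{\otimes2q}$ with $|\sigma|\le1$. By interpolation, its Schatten norm of order $4/3$ is at most $|g|^{1/2}$. The function $h_\omega$ is an orthogonal projection of $g$. H\"older's inequality for Schatten norms and Lemma~\ref{lem:paths} therefore give
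\[
 \E|h_\omega|^2=\E\ip g{h_\omega}\le\E\bigl[|g|^{1/2}\|h_\omega\|_{\sA_\omega}\bigr]
 \le2\lambda^{-q/4}(\E|g|)^{1/2}(\E|h_\omega|^2)^{1/2}.
\]
Hence $\E|h_\omega|^2\le4\lambda^{-q/2}\E|g|$. Summing over the types and using Lemma~\ref{lem:separated} and \eqref{eq:blocks}, we obtain
\[
 \E|g^{=d}|^2\le8(2q)^q(d+1)^q\Bigl(\frac{4\ell^3}N\Bigr)^{q/2}\E|g|,
\]
which is \eqref{eq:level}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:paths}]
\emph{Step 1: the coefficients.}
Let $L\le d$ be the total length of the paths. Number their edges $1,\ldots,L$, path by path, and from tail to head within each path. An edge has a \emph{label} $e\in[K]\times\{+,-\}$, which records its matrix and its orientation. If $a$ and $a'$ are its endpoints on the head side and on the tail side, the corresponding variable is
\[
 Z^{(c,+)}(a,a'):=X^c_{aa'}\qquad\text{or}\qquad Z^{(c,-)}(a,a'):=X^c_{a'a}.
\]
A term of type $\omega$ is specified uniquely by the $q+L$ vertices of its paths, the labels $\mathbf e=(e_1,\ldots,e_L)$, and the Wick monomial $\mathfrak m$ formed by its cycles. The path variables are distinct and do not occur in $\mathfrak m$. So the monomial of the term is the ordinary product of $\mathfrak m$ and the path variables.

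Two terms of type $\omega$ with the same $(\mathbf e,\mathfrak m)$ are mapped to each other by a permutation of $[N]$. Permutation matrices are orthogonal, so the two terms have the same coefficient $\gamma(\mathbf e,\mathfrak m)$ in $g^{=d}$. Define a random tensor $\varphi$ with $L$ label slots by
\[
 \varphi_{\mathbf e}:=\sum_{\mathfrak m}\gamma(\mathbf e,\mathfrak m)\,\mathfrak m.
\]
For each $\mathfrak m$, the number of ways to choose the path vertices is at least $(mB)^{q+L}\prod_{j<\ell}(1-j/B)$, and the last product is at least $3/4$. By orthogonality,
\begin{equation}\label{eq:lower}
 \E|h_\omega|^2\ge\tfrac34(mB)^{q+L}\,\E|\varphi|^2.
\end{equation}

\emph{Step 2: adding one edge at a time.}
For a block $\sS$, let $\E_\sS$ integrate out all variables $X^c_{ab}$ with $a\in\sS$ or $b\in\sS$. This operator annihilates the Wick monomials that have a vertex in $\sS$ and fixes the others.

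For $0\le i\le L$, an \emph{$i$-configuration} $\mathfrak c$ is a choice of $q+i$ vertices in distinct blocks: one for each tail, and one for the head side endpoint of each of the edges $1,\ldots,i$. The \emph{current head} of a path is its last chosen vertex. For $j\le i$, let $\mathfrak c_j^+$ and $\mathfrak c_j^-$ be the endpoints of edge $j$ on the head side and on the tail side. Let $\E_{\mathfrak c}$ be the product of the operators $\E_\sS$ over the blocks that $\mathfrak c$ meets. Define a tensor $f_i$ with $q$ head slots, $q$ tail slots and $L-i$ label slots by
\begin{equation}\label{eq:fi}
 f_i(\mathbf a,\mathbf b,e_{i+1},\ldots,e_L):=\sum_{\mathfrak c}\ \sum_{e_1,\ldots,e_i}\ \Bigl(\prod_{j\le i}Z^{e_j}(\mathfrak c_j^+,\mathfrak c_j^-)\Bigr)\E_{\mathfrak c}\varphi_{\mathbf e},
\end{equation}
where $\mathfrak c$ runs over the $i$-configurations with current heads $\mathbf a$ and tails $\mathbf b$. By Step~1, $f_L=h_\omega$.

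Let $f_i^\sS$ be obtained from $\E_\sS f_i$ by setting to zero all entries with a tail index in $\sS$. This operation removes from \eqref{eq:fi} every configuration that meets $\sS$. Indeed, a vertex of $\mathfrak c$ in $\sS$ is either a tail or an endpoint of a chosen edge, and the variable of that edge is centered and independent of the other factors. In the remaining summands, $\E_{\mathfrak c}$ is replaced by $\E_\sS\E_{\mathfrak c}$.

Consider the path that contains edge $i+1$. We display only its head slot and the label slot $e_{i+1}$. The preceding description shows that
\begin{equation}\label{eq:recursion}
 f_{i+1}(a)=\sum_{a'\notin\sS}\sum_eZ^e(a,a')\,f_i^\sS(a',e),\qquad a\in\sS,
\end{equation}
and that $f_i^\sS(a',e)=0$ for $a'\in\sS$. Also $f_{i+1}(a)=0$ if $a$ lies in no block. The variables $Z^e(a,a')$ with $a\in\sS$ and $a'\notin\sS$ form a matrix with $m$ rows and independent standard Gaussian entries. This matrix is independent of $f_i^\sS$.

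\emph{Step 3: the induction.}
From now on, weights are supported on sets $\sA$ that contain no tail slot. Let $v(\sA)$ be the number of head slots in $\sA$, and put $[w]:=\sum_\sA w(\sA)\lambda^{-v(\sA)}$. We claim that for every $i\le L$ and every such family $w$ on the slots of $f_i$,
\begin{equation}\label{eq:induction}
 \E\,\cN_w(f_i)^2\le(mB)^{q+i}\Bigl(1+\frac2\ell\Bigr)^{i/2}[w]^{1/2}\,\E|\varphi|^2.
\end{equation}

For $i=0$, split $f_0$ according to the blocks of its $q$ tails. There are at most $B^q$ pieces. Each is the tensor product of a conditional expectation $\varphi'$ of $\varphi$ and of $q$ identity matrices of size $m$, one between each head and its tail. Such an identity contributes a factor $m$ to $\|\cdot\|_\sA^4$ if its head is in $\sA$, and a factor $m^2$ otherwise. The value of $\|\cdot\|_\sA^4$ on the piece is thus at most $m^{2q-v(\sA)}|\varphi'|^4$. Since $\lambda\le m$, the value of $\cN_w^2$ is at most $m^q[w]^{1/2}|\varphi'|^2$. Lemma~\ref{lem:flat}(i) and $\E|\varphi'|^2\le\E|\varphi|^2$ give \eqref{eq:induction} for $i=0$.

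Assume \eqref{eq:induction} for $i$, and let $w$ be a family of weights for $f_{i+1}$. To a set $\sA$ of slots of $f_{i+1}$ we associate two sets $\sA',\sA''$ of slots of $f_i$. Both agree with $\sA$ on the slots not displayed in \eqref{eq:recursion}. The two contracted slots $a',e$ belong to $\sA'$ and not to $\sA''$ if the new head slot $a$ belongs to $\sA$. Otherwise they belong to $\sA''$ and not to $\sA'$. Then $v(\sA')=v(\sA)$ and $v(\sA'')\ge v(\sA)-1$.

Define $w'$ by giving weight $w(\sA)$ to $\sA'$ and weight $2w(\sA)/m$ to $\sA''$, and summing over $\sA$. Since $\lambda\ge1$,
\begin{equation}\label{eq:weights}
 [w']\le\Bigl(1+\frac{2\lambda}m\Bigr)[w]=\Bigl(1+\frac2\ell\Bigr)[w].
\end{equation}
Let $f_{i+1}|_\sS$ be the restriction of $f_{i+1}$ to $a\in\sS$. We apply Lemma~\ref{lem:flat}(ii) to \eqref{eq:recursion} for each $\sA$, passing to complements when the slot $a$ is not in $\sA$. This gives
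\[
 \E_\sS\,\cN_w(f_{i+1}|_\sS)^4\le m^2\,\cN_{w'}(f_i^\sS)^4.
\]
Jensen's inequality for $\E_\sS$ then yields the first inequality in
\[
 \E\,\cN_w(f_{i+1}|_\sS)^2\le m\,\E\,\cN_{w'}(f_i^\sS)^2\le m\,\E\,\cN_{w'}(f_i)^2.
\]
The second follows from Lemma~\ref{lem:flat}(i) and the convexity of $\cN_{w'}^2$. Summing over the $B$ blocks with Lemma~\ref{lem:flat}(i), we obtain
\[
 \E\,\cN_w(f_{i+1})^2\le mB\,\E\,\cN_{w'}(f_i)^2.
\]
Together with \eqref{eq:weights}, this proves \eqref{eq:induction} for $i+1$.

Finally, take $i=L\le\ell$ and let $w$ be the unit weight on $\sA_\omega$, so that $[w]=\lambda^{-q}$. Since $(1+2/\ell)^{\ell/2}\le3$, the bounds \eqref{eq:induction} and \eqref{eq:lower} give
\[
 \E\|h_\omega\|_{\sA_\omega}^2\le3\lambda^{-q/2}(mB)^{q+L}\,\E|\varphi|^2\le4\lambda^{-q/2}\,\E|h_\omega|^2.\qedhere
\]
\end{proof}

\appendix

\section{Proof of Corollary~\ref{cor:BGS}}\label{app}

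\begin{proof}[Proof of Corollary~\ref{cor:BGS}]
We first check that $T$ is log-concave and that $v_N\le4$. In case (a) log-concavity is clear. The mean is zero by invariance, and the Brascamp--Lieb inequality gives $v_N\le1$.

In case (b), the set $\mathcal D$ is convex and invariant, and $|T|^2\le4N$ on it. The second derivative of $\tr_\Gamma$ at $T$ in a direction $T'$ is a sum of at most $|\Gamma|^2$ contractions. In each of them, two distinct vertices carry $T'$ or its conjugate and the others carry $T$ or its conjugate.

A bubble has no cut vertex, because any two edges at a vertex lie on a common two-colored cycle. By the $st$-numbering theorem~\cite{LEC}, its vertices can be ordered so that the two marked vertices come first and last, and every other vertex has both an earlier and a later neighbor. Contract the tensors in this order. Each intermediate vertex acts as a flattening of $T$ or $\overline T$, tensored with an identity, and has norm at most $2$ when $T\in\mathcal D$. So each contraction has modulus at most $2^{|\Gamma|-2}|T'|^2$. The Hessian of $V$ thus has norm at most $1/4$ on $\mathcal D$, and $|T|^2+V(T)$ is convex there.

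The group $U(N)^p$ acts irreducibly on the real space $\cT$, so $T$ is centered with scalar covariance. We can therefore write
\[
 T=\sqrt{v_N/2}\;N^{-(p-1)/2}J,\qquad T_0=\sqrt{1/2}\;N^{-(p-1)/2}G,
\]
where $J$ satisfies Assumption~\ref{ass} with $\Sigma=\Id$ and $G$ is standard Gaussian. Let $\nu$ be the law of $(S/\sqrt N,\ldots,S/\sqrt N)$ under $\varrho$, and let $\beta':=\beta\sqrt{2v_N}$. Then $f_N(T)=F_{\beta',\nu}(J)$ and $f_N(\sqrt{v_N}\,T_0)=F_{\beta',\nu}(G)$, and Theorem~\ref{thm:main} gives the comparison.

It remains to treat $V=t\Tr M^2$, where $M:=T_{(1)}T_{(1)}^*$. This potential is convex, being a multiple of the fourth power of a Schatten norm. Integration by parts along the dilation field in real dimension $2N^p$ gives
\[
 \E\Tr M+2t\,\E\Tr M^2=N.
\]
By invariance, $\E M=v_N\Id$. Since $\sum_{a,b}|\nabla M_{ab}|^2\le CN|T|^2$, the Brascamp--Lieb inequality yields
\[
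 \E|M-v_N\Id|^2\le CN^{1-p}\cdot N\,\E|T|^2\le CN^{3-p}.
\]
Hence $v_N+2tv_N^2=1+O(tN^{2-p})$, and $v_N$ converges to the positive root of $v+2tv^2=1$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AYZ} N. Alon, R. Yuster and U. Zwick, Color-coding, \emph{J. ACM} 42 (1995).
\bibitem{ABC} A. Auffinger, G. Ben Arous and J. \v Cern\'y, Random matrices and complexity of spin glasses, \emph{Comm. Pure Appl. Math.} 66 (2013).
\bibitem{AC} A. Auffinger and W.-K. Chen, Universality of chaos and ultrametricity in mixed $p$-spin models, \emph{Comm. Pure Appl. Math.} 69 (2016).
\bibitem{BS} E. Bates and Y. Sohn, Balanced multi-species spin glasses, arXiv:2507.06522.
\bibitem{Bi} P. Biane, Free hypercontractivity, \emph{Comm. Math. Phys.} 184 (1997).
\bibitem{BKL} P. Bizeul, B. Klartag and J. Lehec, Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture, arXiv:2610.05474.
\bibitem{BGS} V. Bonzom, R. Gurau and M. Smerlak, Universality in $p$-spin glasses with correlated disorder, \emph{J. Stat. Mech.} (2013); arXiv:1206.5539.
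\bibitem{Boz} M. Bo\.zejko, Ultracontractivity and strong Sobolev inequality for $q$-Ornstein--Uhlenbeck semigroup $(-1<q<1)$, \emph{Infin. Dimens. Anal. Quantum Probab. Relat. Top.} 2 (1999).
\bibitem{CH} P. Carmona and Y. Hu, Universality in Sherrington--Kirkpatrick's spin glass model, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 42 (2006).
\bibitem{Cha} S. Chatterjee, \emph{Superconcentration and Related Topics}, Springer, 2014.
\bibitem{Chen} W.-K. Chen, The Aizenman--Sims--Starr scheme and Parisi formula for mixed $p$-spin spherical models, \emph{Electron. J. Probab.} 18 (2013).
\bibitem{CFP} T. Courtade, M. Fathi and A. Pananjady, Existence of Stein kernels under a spectral gap, and discrepancy bounds, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 55 (2019).
\bibitem{DM1} S. Dartois and B. McKenna, Injective norm of real and complex random tensors I: From spin glasses to geometric entanglement, arXiv:2404.03627.
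\bibitem{DM2} S. Dartois and B. McKenna, A moment-based approach to the injective norm of random tensors, arXiv:2603.01342.
\bibitem{El} R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, \emph{Geom. Funct. Anal.} 23 (2013).
\bibitem{EL} R. Eldan and J. Lehec, Bounding the norm of a log-concave vector via thin-shell estimates, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2116, Springer, 2014.
\bibitem{GM} A. Guionnet and E. Maurel-Segala, Combinatorial aspects of matrix models, \emph{ALEA} 1 (2006).
\bibitem{Gu} R. Gurau, Universality for random tensors, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 50 (2014).
\bibitem{HNQ} P. Hayden, S. Nezami, X.-L. Qi, N. Thomas, M. Walter and Z. Yang, Holographic duality from random tensor networks, \emph{J. High Energy Phys.} (2016).
\bibitem{Kl} B. Klartag, Logarithmic bounds for isoperimetry and slices of convex sets, \emph{Ars Inven. Anal.} (2023).
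\bibitem{KL} B. Klartag and J. Lehec, Isoperimetric inequalities in high-dimensional convex sets, \emph{Bull. Amer. Math. Soc.} 62 (2025); arXiv:2406.01324.
\bibitem{KP} B. Klartag and E. Putterman, Spectral monotonicity under Gaussian convolution, \emph{Ann. Fac. Sci. Toulouse Math.} 32 (2023).
\bibitem{KMW} D. Kunisky, C. Moore and A. S. Wein, Tensor cumulants for statistical inference on invariant distributions, \emph{Proceedings of FOCS} (2024).
\bibitem{LEC} A. Lempel, S. Even and I. Cederbaum, An algorithm for planarity testing of graphs, in \emph{Theory of Graphs (Rome, 1966)}, Gordon and Breach, 1967.
\bibitem{MS} D. Mikulincer and Y. Shenfeld, The Brownian transport map, \emph{Probab. Theory Related Fields} 190 (2024).
\bibitem{Nu} D. Nualart, \emph{The Malliavin Calculus and Related Topics}, 2nd ed., Springer, 2006.
\bibitem{OAI} OpenAI, All-temperature pressure for orthogonally invariant Ising spin glasses, preprint, github.com/openai/math (2026).
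\bibitem{Pa} D. Panchenko, The Parisi formula for mixed $p$-spin models, \emph{Ann. Probab.} 42 (2014).
\bibitem{SS} M. Sawhney and M. Sellke, Free energy universality of spherical spin glasses, arXiv:2408.13701.
\bibitem{Ta1} M. Talagrand, The Parisi formula, \emph{Ann. of Math.} 163 (2006).
\bibitem{Ta2} M. Talagrand, Free energy of the spherical mean field model, \emph{Probab. Theory Related Fields} 134 (2006).
\bibitem{We} H. Weyl, \emph{The Classical Groups}, Princeton University Press, 1939.
\end{thebibliography}

\end{document}
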